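\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\delta}
\newcommand{\outdeg}{\operatorname{outdeg}}

\title{All-Pairs Shortest Paths in Directed Graphs\\
with $\Ot(mn)$ Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a \emph{deterministic} parallel algorithm for all-pairs shortest paths in directed graphs with real edge weights that has $\Ot(mn)$ work and \emph{polylogarithmic} depth. Up to polylogarithmic factors, the work equals that of Johnson's sequential algorithm, and for sparse graphs it equals the size of the output. The best previous depth with this work was $\Ot(n^{2/3}/m^{1/3})$ [Karczmarz and Sankowski, SODA'21]. To our knowledge, these two bounds had not been achieved together even for the transitive closure of a sparse graph, with or without randomization. If the graph has a negative cycle, our algorithm returns one with the fewest edges. We also compute hop-bounded distances in polylogarithmic depth.

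We build on the reliable hubs of Karczmarz and Łącki [ESA'19], where each hub set is derived from shortest path trees rooted at the previous one. Our new ingredient is a procedure that extends distances through a whole hub set with near-linear work and polylogarithmic depth. With it, the trees of each level can be obtained from those of the earlier levels, without a hop-by-hop search.
\end{abstract}

\section{Introduction}\label{sec:intro}

Parallel algorithms for paths in sparse digraphs commonly follow a plan due to Ullman and Yannakakis~\cite{UY91}. One picks a set of $\Ot(n/d)$ \emph{hubs}, that is, vertices meeting a shortest path between every two vertices that are at least $d$ hops apart.\footnote{As usual, $n$ and $m$ are the numbers of vertices and edges, and $\Ot(\cdot)$ hides factors polylogarithmic in $n$. The \emph{work} of a parallel algorithm is its total number of operations, and its \emph{depth} is its parallel running time.} Next, one searches $d$ hops away from each hub. Finally, one repeatedly squares the matrix of hub-to-hub distances.

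This plan has two costs, which pull in opposite directions. The searches advance one hop at a time, so they need depth $d$. The matrix is dense even if the graph is sparse, so squaring it takes $(n/d)^3$ work. For $m=O(n)$, matching the $\Ot(mn)$ time of Johnson's algorithm~\cite{Johnson77} forces $d$ to be about $n^{1/3}$, whereas polylogarithmic depth forces nearly cubic work. It has remained open whether all-pairs shortest paths (APSP), or just the transitive closure, can be computed with $\Ot(mn)$ work and polylogarithmic depth.

In this paper we show that they can. Our starting point is an idea that Karczmarz and Łącki~\cite{KL19} introduced for dynamic graphs. To certify that a set is a hub set for one hop-length, it is enough to check that it blocks the shortest path trees rooted at the hubs for a smaller hop-length. Thus, as the trees get deeper, fewer of them are needed. We use the trees of such a hierarchy for a second purpose. They tell a Bellman--Ford computation where it may skip ahead, and this removes both the hop-by-hop searches and the dense matrix.

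\subsection{Our Contribution}

We give a deterministic algorithm with $\Ot(mn)$ work and polylogarithmic depth that, for a real-weighted digraph, either computes all distances and shortest path trees or finds a negative cycle with the fewest edges (Theorem~\ref{thm:apsp}). Edge weights are only added and compared. If there is no negative cycle, we can also compute the distances from $k$ sources under every hop bound $1,\ldots,h$, with $\Ot(mn+khm)$ work and polylogarithmic depth (Corollary~\ref{cor:hops}). For $kh\geq n$ this is, up to polylogarithmic factors, the work of running $h$ Bellman--Ford steps from each source.

\paragraph{Distances through a set of hubs.}
Suppose that each hub $c$ already has a shortest path tree, and that some source has an estimate $a(c)$ of its distance to $c$. We would like to find $\min_c\{a(c)+\dist(c,v)\}$ for all vertices $v$. Trying all pairs $(c,v)$ is too much work. A Bellman--Ford computation started from the values $a(c)$ needs only $O(m)$ work per step, but it may need $n-1$ steps.

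Call the best hub for $v$ the \emph{owner} of $v$. The owner of $v$ also owns every vertex on its tree path to $v$. Hence a vertex only has to pass on the best hub it has heard of. The filtered broadcast of Bernstein and Nanongkai~\cite{BN19} rests on the same property. Our new step is to let a vertex pass this hub not just to its neighbours, but also along $O(\log n)$ jump pointers \emph{in the tree of that very hub}. The pointers are chosen so that each vertex of a tree is $O(\log^2 n)$ jumps away from the root. The true owner is never displaced along the way, so $O(\log^2 n)$ rounds suffice. All the trees together may have $\Theta(n^2)$ pointers or more. However, in a single round each vertex reads the pointers of only one tree, so a round costs $\Ot(m)$ work.

\paragraph{Building the trees.}
The above procedure needs the trees that we are trying to compute. We break this circle by doubling the hop bound. Distances with a hop bound of $O(d)$ are ordinary distances in a layered graph with $O(dm)$ edges. There, the procedure extends the hop bound of one source by $d$ with $\Ot(dm)$ work. We cannot afford this for all $n$ sources, but we can for $\Ot(n/d)$ of them. This is exactly the number of trees that the hub hierarchy needs in order to produce its next level. Each of the $O(\log n)$ levels therefore costs $\Ot(mn)$ work. A second pass, from the sparsest level to the densest, removes the hop bounds.

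\medskip
Two limitations should be noted. We do not reduce the work below $\Ot(mn)$ when there is only one source. Moreover, for very dense graphs $\Ot(mn)$ is no longer the best sequential bound, as real-weighted APSP can now be solved in $O(n^{2.993})$ time (see~\cite{EZ26}).

\subsection{Related Work}

Repeated squaring solves APSP with $\Ot(n^3)$ work and polylogarithmic depth. For the transitive closure, fast matrix multiplication lowers the work to $n^{\omega+o(1)}$. Neither bound benefits from sparsity. The following algorithms do.
\begin{itemize}
\item Ullman and Yannakakis~\cite{UY91} compute the transitive closure by a Monte Carlo algorithm with $\Ot(mn+n^3/d^2)$ work and $\Ot(d)$ depth, for any $d\in[1,n]$.
\item Bringmann, Hansen and Krinninger~\cite{BHK17} solve the single-source problem with real weights, and detect negative cycles, by a randomized algorithm with $\Ot(mn+(n/d)^3)$ work and $\Ot(d)$ depth.
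\item Karczmarz and Sankowski~\cite{KS21} achieve the same trade-off for all pairs, deterministically. They also find a negative cycle with the fewest edges in $\Ot(mn)$ sequential time.
\item One can run a single-source algorithm with almost-linear work from every vertex. For sparse graphs this gives depth $n^{1/2+o(1)}$, both for reachability~\cite{JLS19} and for nonnegative integer weights~\cite{CF23,RHMGZ23}. Recent results~\cite{ABPS26,HLMT26} reduce the depth for denser graphs, but it stays polynomial. These algorithms are randomized.
\item Kogan and Parter~\cite{KP26} solve single-source reachability by a randomized algorithm with polylogarithmic depth and $\Ot(T^{\omega/2})$ work, where $T$ is the size of the transitive closure. Note that $T$ can be $\Theta(n^2)$ in a sparse graph.
\end{itemize}

The closest work is~\cite{KS21}, which adapts the hierarchy of~\cite{KL19} to real weights and builds its trees by Bellman--Ford steps. The definitions and lemmas of Section~\ref{sec:hubs} come from these two papers, and blocker sets are due to King~\cite{King99}. Passing distances down a hub hierarchy goes back to Bernstein~\cite{Bernstein16}, and we use it in the form given in~\cite{BN19}. The filtered broadcast of~\cite{BN19} is a distributed procedure that processes the hubs in random batches and moves one edge per round. Heavy paths~\cite{ST83} and shortcuts in a single tree~\cite{Thorup97} are classical. What is new here is Lemma~\ref{lem:through} and its use in constructing the hierarchy itself.

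\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} sets up the notation and collects the facts about hubs that we need. Section~\ref{sec:through} describes how to extend distances through a set of hubs. Section~\ref{sec:hierarchy} builds the hierarchy, and Section~\ref{sec:apsp} derives the all-pairs algorithm and its consequences.

\section{Preliminaries}\label{sec:prelim}

The input is a digraph $G=(V,E)$ without parallel edges, with weights $w:E\to\mathbb{R}$. We assume $m\geq n\geq 2$. A \emph{walk} may repeat vertices, and a \emph{path} may not. A walk $P$ has \emph{hop-length} $|P|$, its number of edges, and \emph{weight} $w(P)$. Its vertices occupy \emph{positions} $0,\ldots,|P|$. The empty walk at a vertex has weight zero.

We write $\dist^h(u,v)$ for the least weight of a $u\to v$ walk with at most $h$ edges, and set it to $\infty$ if there is no such walk. In a graph $X$ with no negative cycle, $\dist_X(u,v)$ is the distance from $u$ to $v$. The subscript is omitted for $X=G$. Recall that every negative closed walk contains a negative cycle with no more edges.

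It is convenient to exclude cycles of weight zero. To this end we replace each weight $w(e)$ by the pair $(w(e),1)$. Pairs are added coordinatewise and compared lexicographically. The same cycles are negative as before, no cycle has weight zero, and the original distances, hop-bounded or not, are the first coordinates of the new ones. Our proofs use only that the weights lie in a totally ordered abelian group, so we keep writing them as numbers.

The model of computation is the CREW PRAM. We freely use prefix sums, sorting, pointer doubling, and the computation of subtree sizes in a rooted tree. Each of these has a deterministic implementation with near-linear work and polylogarithmic depth~\cite{JaJa92}. All our algorithms are deterministic.

\subsection{Hop-Bounded Shortest Path Trees}

\begin{definition}
The \emph{layered graph} $L_k$ has vertex set $V\times\{0,\ldots,k\}$. For each $i<k$, it has an edge $(x,i)\to(y,i+1)$ of weight $w(xy)$ for every $xy\in E$, and an edge $(x,i)\to(x,i+1)$ of weight zero for every $x\in V$.

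The \emph{$k$-table} of a vertex $u$ consists of the values $\dist^i(u,v)$ for all $0\leq i\leq k$ and $v\in V$.
\end{definition}

The graph $L_k$ is acyclic, whether or not $G$ has negative cycles. For $i\leq j$, the distance from $(x,i)$ to $(y,j)$ in $L_k$ is $\dist^{j-i}(x,y)$. So the $k$-table of $u$ lists the distances from $(u,0)$ in $L_k$. Given this table, we obtain a shortest path tree from $(u,0)$ with $\Ot(km)$ work and polylogarithmic depth: every other reachable vertex picks an incoming edge that attains its distance.

\subsection{Hubs and Blocker Sets}\label{sec:hubs}

The results of this subsection are known~\cite{KL19,KS21}. We prove them in the form we need.

\begin{definition}
A $u\to v$ walk $P$ is \emph{minimal} if $w(P)=\dist^{|P|}(u,v)$ and every $u\to v$ walk with fewer edges is strictly heavier than $P$.
\end{definition}

Each finite value $\dist^h(u,v)$ is attained by a minimal walk with at most $h$ edges, namely by an optimal walk with the fewest edges.

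\begin{lemma}\label{lem:exchange}
Let $P=P_1P_2P_3$ be a minimal walk.
\begin{enumerate}
\item $P_2$ is minimal. If $P_2'$ is a minimal walk with the same endpoints and hop-length as $P_2$, then $P_1P_2'P_3$ is minimal.
\item If no negative cycle has at most $|P|$ edges, then $P$ is a path.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P_2$ were not minimal, it could be replaced by a lighter walk with no more edges, or by a walk with fewer edges that is no heavier. Either replacement contradicts the minimality of $P$. The walks $P_2$ and $P_2'$ have equal weights, so $P_1P_2'P_3$ has the same endpoints, weight and hop-length as $P$.

If $P$ repeats a vertex, then it has a nonempty closed subwalk. This subwalk is minimal, hence strictly lighter than the empty walk. So it contains a negative cycle with at most $|P|$ edges.
\end{proof}

\begin{definition}
A set $H\subseteq V$ is a \emph{$d$-hub set} if, for every minimal walk with $d$ edges, some minimal walk with $d$ edges and the same endpoints contains a vertex of $H$.
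\end{definition}

\begin{lemma}\label{lem:window}
Let $H$ be a $d$-hub set, let $P$ be a minimal $u\to v$ walk, and let $0\leq s\leq |P|-d$. There is a minimal $u\to v$ walk with $|P|$ edges that has a vertex $z\in H$ at some position $p\in[s,s+d]$. In particular,
\[ w(P)=\dist^p(u,z)+\dist^{|P|-p}(z,v). \]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:exchange}, the part of $P$ between positions $s$ and $s+d$ is minimal and can be replaced by a minimal walk with $d$ edges that meets $H$. The resulting walk is minimal, and so are its parts before and after $z$.
\end{proof}

The next lemma is the step that produces the hierarchy. It only looks at walks that start at the current hubs.

\begin{lemma}\label{lem:double}
Let $H$ be a $d$-hub set. Let $\mathcal{P}$ contain one minimal $z\to v$ walk with $d$ edges for each pair $(z,v)\in H\times V$ for which such a walk exists. Let $B$ be a \emph{blocker set} of $\mathcal{P}$, that is, a set of vertices meeting every walk of $\mathcal{P}$. Then $B$ is a $2d$-hub set.
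\end{lemma}
\begin{proof}
Take a minimal walk with $2d$ edges. By Lemma~\ref{lem:window} with $s=0$, we may assume that it has a vertex $z\in H$ at a position $p\leq d$. Its part between positions $p$ and $p+d$ is a minimal walk with $d$ edges starting at $z$. Replace that part by the walk of $\mathcal{P}$ with the same endpoints. The result is minimal and meets $B$.
\end{proof}

\begin{theorem}[Berger, Rompel and Shor~\cite{BRS94}]\label{thm:brs}
Given a family of nonempty subsets of an $n$-element set, of total size polynomial in $n$, a set meeting all of them, of size $O(\log n)$ times the minimum, can be found deterministically in polylogarithmic time with a number of processors linear in the input size.
\end{theorem}

\begin{corollary}\label{cor:blocker}
Given a family $\mathcal{P}$ of at most $n^2$ paths with $d$ edges each, a blocker set of size $O(\frac{n}{d}\log^2 n)$ can be found with $\Ot(d|\mathcal{P}|+n)$ work and polylogarithmic depth.
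\end{corollary}
\begin{proof}
In any subfamily of $\mathcal{P}$, some vertex lies on at least a $d/n$ fraction of the paths. Choosing such vertices greedily shows that a blocker set of size $O(\frac nd\log n)$ exists. Now apply Theorem~\ref{thm:brs}.
\end{proof}

\begin{lemma}\label{lem:cycle}
Suppose that $G$ has a negative cycle, and let $\ell$ be the fewest edges such a cycle can have. If $H$ is a $d$-hub set and $d\leq\ell$, then $\dist^\ell(z,z)<0$ for some $z\in H$.
\end{lemma}
\begin{proof}
Let $u$ lie on a negative cycle with $\ell$ edges. The value $\dist^\ell(u,u)<0$ is attained by a minimal closed walk, which has exactly $\ell$ edges by the choice of $\ell$. By Lemma~\ref{lem:window}, we may assume that this walk meets $H$. Restart it at that vertex.
\end{proof}

\section{Distances Through a Set of Hubs}\label{sec:through}

In this section $X$ is a weighted digraph with no negative cycle and at most $2n^2$ vertices. Later it will be either $G$ or a layered graph. We set $R=\lceil(\log_2(2n^2)+2)^2\rceil=O(\log^2 n)$.

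\begin{definition}\label{def:guide}
A \emph{guide} for a vertex $c$ of $X$ gives constant-time access, for each vertex $x$ reachable from $c$, to the distance $\dist_X(c,x)$ and to the length and the entries of an array $J_c(x)$. Each entry is either blank or a vertex reachable from $c$. We require that for every such $x$ there is a sequence $c=x_0,x_1,\ldots,x_r=x$, called a \emph{route}, such that
\begin{enumerate}
\item $r\leq R$, and $x_{i+1}$ appears in $J_c(x_i)$ for all $i<r$;
\item $x_0,\ldots,x_r$ lie, in this order, on a shortest $c\to x$ path.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:guide}
Given the distances and a shortest path tree $T$ from $c$ in $X$, a guide for $c$ with $|J_c(x)|\leq\outdeg_X(x)+O(\log n)$ can be computed with $\Ot(|V(X)|)$ work and polylogarithmic depth.
\end{lemma}
\begin{proof}
For each vertex $x$ of $T$ that is not a leaf, let $g(x)$ be a child of $x$ with the largest subtree. Call the edge from $x$ to $g(x)$ \emph{heavy}, and all other tree edges \emph{light}. The array $J_c(x)$ lists the children of $x$, together with those of the iterates $g^{2}(x),g^{4}(x),g^{8}(x),\ldots$ that are defined. Since $T$ is a subgraph of $X$, there are at most $\outdeg_X(x)$ children. The arrays are computed from the subtree sizes by pointer doubling.

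Let $N=|V(T)|$ and consider the tree path from $c$ to $x$. The subtree size at least halves along each light edge, so this path has at most $\log_2 N$ light edges. They split it into at most $\log_2N+1$ stretches of heavy edges. A stretch with $t<N$ edges is crossed with one jump for each nonzero binary digit of $t$, and a light edge is crossed with one jump. This gives a route along the tree path with at most $(\log_2N+1)^2+\log_2N\leq R$ jumps.
\end{proof}

Let $C\subseteq V(X)$ be a set of \emph{centers} with finite \emph{offsets} $a(c)$, and fix a total order on $C$. If a center $c$ reaches $x$, its \emph{bid} for $x$ is the pair
\[ b_c(x)=\bigl(a(c)+\dist_X(c,x),\;c\bigr). \]
Bids are compared lexicographically, so distinct centers never tie. The \emph{owner} of $x$ is the center with the smallest bid for $x$, provided that some center reaches $x$.

\begin{lemma}\label{lem:owner}
If $c$ owns $x$, then $c$ owns every vertex $y$ on every shortest $c\to x$ path.
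\end{lemma}
\begin{proof}
Suppose $b_{c'}(y)<b_c(y)$ for some center $c'$. Add $\dist_X(y,x)$ to the first coordinates of both bids. This preserves the inequality. The right-hand side becomes $b_c(x)$, because $y$ is on a shortest $c\to x$ path. The left-hand side becomes at least $b_{c'}(x)$, by the triangle inequality. Hence $b_{c'}(x)<b_c(x)$, a contradiction.
\end{proof}

We can now prove the main technical lemma. Its work bound does not depend on the number of centers or on the total size of their guides.

\begin{lemma}\label{lem:through}
Suppose that each center has a guide stored in memory. For $x\in V(X)$, let $\beta(x)\geq1$ be an upper bound on $|J_c(x)|$ over all centers $c$ that reach $x$, and suppose that $\sum_x\beta(x)$ is polynomial in $n$. Then the values
\[ \varphi(x)=\min_{c\in C}\{a(c)+\dist_X(c,x)\},\qquad x\in V(X), \]
can be computed with $\Ot\bigl(\sum_x\beta(x)\bigr)$ work and polylogarithmic depth.
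\end{lemma}
\begin{proof}
Each vertex $x$ holds at most one bid, which is always of the form $b_c(x)$. Initially each center $c$ holds $b_c(c)$, and the other vertices hold nothing. We perform $R$ rounds, each consisting of two steps.
\begin{enumerate}
\item Each vertex $x$ that holds a bid, say $b_c(x)$, sends $b_c(y)$ to every vertex $y$ in $J_c(x)$.
\item Each vertex keeps the smallest among the bid it held and the bids it received.
\end{enumerate}
At the end, $x$ reports the first coordinate of its bid, or $\infty$ if it holds none.

In a round, $x$ reads a single array, so at most $\sum_x\beta(x)$ bids are sent. Each is computed in constant time from a guide. We allocate space for the bids by prefix sums and deliver them by sorting. Thus a round takes $\Ot(\sum_x\beta(x))$ work and polylogarithmic depth, and so do all $R$ rounds.

It remains to prove correctness. A vertex that no center reaches never gets a bid. Let $x$ be any other vertex, let $c$ be its owner, and let $c=x_0,\ldots,x_r=x$ be a route in the guide of $c$. By Lemma~\ref{lem:owner}, $c$ owns every $x_i$. So once $x_i$ gets the bid $b_c(x_i)$, it keeps that bid forever. The vertex $x_0$ holds $b_c(x_0)$ from the start. If $x_i$ holds $b_c(x_i)$ after round $i$, then it sends $b_c(x_{i+1})$ to $x_{i+1}$ in round $i+1$. By induction, $x$ holds $b_c(x)$ after round $r\leq R$, and reports $\varphi(x)$.
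\end{proof}

\section{Building the Hub Hierarchy}\label{sec:hierarchy}

In this section $G$ may have negative cycles. For $1\leq d<n$, we say that a $d$-hub set $H$ is \emph{prepared} if for each $z\in H$ we have stored
\begin{itemize}
\item the $2d$-table of $z$,
\item a shortest path tree $T_z$ from $(z,0)$ in $L_{2d}$, and
\item the guide for $(z,0)$ obtained from $T_z$ by Lemma~\ref{lem:guide}.
\end{itemize}
Note that $L_{2d}$ has $(2d+1)n\leq2n^2$ vertices. Once the table of $z$ is known, its tree and guide take $\Ot(dm)$ further work and polylogarithmic depth.

We first show that a prepared $d$-hub set lets us perform $d$ Bellman--Ford steps at once, from any source.

\begin{lemma}\label{lem:extend}
Let $H$ be a prepared $d$-hub set, let $u\in V$, and let $k\geq d$. The $k$-table of $u$ can be extended to its $(k+d)$-table with $\Ot(dm)$ work and polylogarithmic depth.
\end{lemma}
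\begin{proof}
Let $X$ be the subgraph of $L_{k+d}$ formed by the layers $k-d,\ldots,k+d$. It is a copy of $L_{2d}$. The centers are the vertices $(z,p)$ with $z\in H$, $k-d\leq p\leq k$ and $\dist^p(u,z)<\infty$. The offset of $(z,p)$ is $\dist^p(u,z)$, which is read from the table of $u$.

A guide for $(z,p)$ in $X$ is obtained from the stored guide for $(z,0)$ by shifting each layer $i$ to the layer $i+p$. Entries that land beyond the layer $k+d$ are treated as blank. The stored guide covers all the layers we need, because $k+d-p\leq2d$. Shifting preserves distances. A route to a vertex of $X$ never visits a later layer than that vertex, so it uses no blanked entry. The shift is applied whenever the guide is read, and nothing is copied.

We may therefore apply Lemma~\ref{lem:through} with $\beta(v,i)=\outdeg_G(v)+O(\log n)$. With $\Ot(dm)$ work it gives, for all $v\in V$ and $k<h\leq k+d$, the value
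\[ \varphi(v,h)=\min_{z\in H}\;\min_{k-d\leq p\leq k}\bigl\{\dist^p(u,z)+\dist^{h-p}(z,v)\bigr\}. \]
We claim that
\[ \dist^h(u,v)=\min\{\dist^k(u,v),\,\varphi(v,h)\}. \]
Each finite term on the right is the weight of a $u\to v$ walk with at most $h$ edges, so the right-hand side is at least $\dist^h(u,v)$. For the converse, we may assume $\dist^h(u,v)<\dist^k(u,v)$. Then $\dist^h(u,v)$ is attained by a minimal walk $P$ with $k<|P|\leq h$. Lemma~\ref{lem:window} with $s=k-d$ gives $z\in H$ and $p\in[k-d,k]$ such that
\[ w(P)=\dist^p(u,z)+\dist^{|P|-p}(z,v)\geq\dist^p(u,z)+\dist^{h-p}(z,v)\geq\varphi(v,h).\qedhere \]
\end{proof}

A vertex that becomes a hub at some level need not have been a hub before. Its table is built from scratch, using all the earlier levels in turn.

\begin{lemma}\label{lem:table}
Suppose that we have a prepared $2^i$-hub set $H_i$ for each $i=0,\ldots,j$. For any $u\in V$ and $1\leq k\leq2^{j+2}$, the $k$-table of $u$ can be computed with $\Ot(km)$ work and polylogarithmic depth.
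\end{lemma}
\begin{proof}
One Bellman--Ford step gives the $1$-table. For $i=0,\ldots,j$, Lemma~\ref{lem:extend} with $H_i$ turns the $2^i$-table into the $2^{i+1}$-table. Two more applications with $H_j$ give the $(3\cdot2^j)$-table and then the $2^{j+2}$-table. We stop as soon as the hop bound is at least $k$. There are $O(\log n)$ applications, and their parameters $d$ sum to $O(k)$.
\end{proof}

\subsection{The Steps of the Construction}

Let $q=\lceil\log_2n\rceil$. We process the levels $j=0,\ldots,q-1$ in order. Write $d=2^j$, so that $d<n$. When level $j$ begins, the following invariants hold.
\begin{enumerate}
\item For each $i\leq j$ we have a prepared $2^i$-hub set $H_i$ of size $O(\frac{n}{2^i}\log^2n)$.
\item No negative cycle of $G$ has fewer than $d$ edges.
\end{enumerate}

\paragraph{The first level.}
We set $H_0=V$, which is trivially a $1$-hub set. Its $2$-tables are computed by two Bellman--Ford steps from every vertex. Preparing $H_0$ thus takes $\Ot(mn)$ work. The second invariant is vacuous for $d=1$.

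\paragraph{Testing for negative cycles.}
At level $j$ we first look in the stored tables for the least $i\leq2d$ such that $\dist^i(z,z)<0$ for some $z\in H_j$. Let $\ell$ be the fewest edges in a negative cycle, with $\ell=\infty$ if there is none. Any such $i$ is at least $\ell$. By the second invariant, $\ell\geq d$. Hence, by Lemma~\ref{lem:cycle}, the search returns $i=\ell$ if $\ell\leq2d$, and it finds nothing otherwise.

In the former case, the path to $(z,\ell)$ in $T_z$ projects to a negative closed walk with at most $\ell$ edges. By the choice of $\ell$, this walk is a cycle with exactly $\ell$ edges. We output it and stop. In the latter case no negative cycle has at most $2d$ edges, which gives the second invariant for the next level. If $j=q-1$, then $2d\geq n$, so $G$ has no negative cycle at all and the construction is complete. Otherwise we continue as follows.

\paragraph{The next hub set.}
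A minimal $z\to v$ walk with $d$ edges exists if and only if $\dist^d(z,v)<\dist^{d-1}(z,v)$. For $z\in H_j$, we can check this in the table of $z$. If it holds, the path to $(v,d)$ in $T_z$ projects to a walk of weight $\dist^d(z,v)$. That walk must have $d$ edges, so it is minimal. Let $\mathcal{P}$ be the family of these walks. All of them are paths, by Lemma~\ref{lem:exchange} and the test above.

The total size of $\mathcal{P}$ is $O(|H_j|\cdot nd)=\Ot(n^2)$. To list its paths, we compute the $2^i$-th ancestors of all vertices of the trees $T_z$ by pointer doubling, after which each vertex of each path is found independently in $O(\log n)$ time. Let $H_{j+1}$ be the blocker set of $\mathcal{P}$ given by Corollary~\ref{cor:blocker}. It has the required size, and it is a $2d$-hub set by Lemma~\ref{lem:double}. This step takes $\Ot(n^2)$ work.

\paragraph{The next tables.}
To prepare $H_{j+1}$, we need the $4d$-table of each of its vertices. As $4d=2^{j+2}$, Lemma~\ref{lem:table} computes these tables from $H_0,\ldots,H_j$. We do this for all the vertices of $H_{j+1}$ in parallel, and then build their trees and guides. The work is $\Ot(|H_{j+1}|\cdot dm)=\Ot(mn)$. This restores the first invariant.

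\medskip
Each of the $O(\log n)$ levels takes $\Ot(mn)$ work and polylogarithmic depth. Together these steps establish the following theorem.

\begin{theorem}\label{thm:hierarchy}
Let $G$ be a real-weighted digraph. With $\Ot(mn)$ work and polylogarithmic depth, one can deterministically either find a negative cycle with the fewest edges, or conclude that $G$ has no negative cycle and compute a prepared $2^j$-hub set $H_j$ of size $O(\frac{n}{2^j}\log^2n)$ for every $j=0,\ldots,q-1$, where $H_0=V$.
\end{theorem}

\begin{corollary}\label{cor:hops}
Let $G$ be a real-weighted digraph with no negative cycle, let $S\subseteq V$, and let $1\leq h\leq n$. The values $\dist^i(s,v)$ for all $s\in S$, $v\in V$ and $i\leq h$ can be computed deterministically with $\Ot(mn+|S|hm)$ work and polylogarithmic depth.
\end{corollary}
\begin{proof}
Build the hierarchy of Theorem~\ref{thm:hierarchy}, and apply Lemma~\ref{lem:table} with $j=q-1$ to all $s\in S$ in parallel.
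\end{proof}

\section{Exact Shortest Paths Between All Pairs}\label{sec:apsp}

Suppose now that $G$ has no negative cycle and that the hierarchy has been built. Every minimal walk is then a path, so it has fewer than $n\leq2^q$ edges. Consequently, $H_q=\emptyset$ is a $2^q$-hub set. We go back through the levels and remove the hop bounds.

\begin{lemma}\label{lem:lift}
Let $0\leq j<q$ and $k=2^{j+1}$. For all $u,v\in V$,
\[ \dist(u,v)=\min\Bigl\{\dist^k(u,v),\;\min_{z\in H_{j+1}}\bigl\{\dist^k(u,z)+\dist(z,v)\bigr\}\Bigr\}. \]
\end{lemma}
\begin{proof}
Each finite term on the right is the weight of a $u\to v$ walk, so none is below $\dist(u,v)$. Suppose that $\dist(u,v)$ is finite, and let $P$ be a minimal walk attaining it. If $|P|\leq k$, then the first term equals $w(P)$. Otherwise, since $H_{j+1}$ is a $k$-hub set, Lemma~\ref{lem:window} with $s=0$ gives $z\in H_{j+1}$ and $p\leq k$ such that
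\[ w(P)=\dist^p(u,z)+\dist^{|P|-p}(z,v)\geq\dist^k(u,z)+\dist(z,v).\qedhere \]
\end{proof}

\begin{theorem}\label{thm:apsp}
Let $G$ be a directed graph with real edge weights. There is a deterministic parallel algorithm with $\Ot(mn)$ work and polylogarithmic depth that either finds a negative cycle with the fewest edges or, if $G$ has no negative cycle, computes the distances between all pairs of vertices and a shortest path tree from every vertex.
\end{theorem}
\begin{proof}
We run the algorithm of Theorem~\ref{thm:hierarchy} and stop if it finds a negative cycle. Otherwise, for $j=q-1,\ldots,0$, we compute for each $u\in H_j$ its distances, a shortest path tree and a guide in $G$. When we reach level $j$, these are available for all the vertices of $H_{j+1}$. This is vacuously true for $j=q-1$.

The vertices $u\in H_j$ are processed in parallel. Let $k=2^{j+1}$. Since $H_j$ is prepared, we know the $k$-table of $u$. We apply Lemma~\ref{lem:through} to $X=G$. The centers are the vertices $z\in H_{j+1}$ with $\dist^k(u,z)<\infty$, the offset of $z$ is $\dist^k(u,z)$, and $\beta(v)=\outdeg_G(v)+O(\log n)$. This evaluates the inner minimum of Lemma~\ref{lem:lift} for all $v$, and so yields all the distances $\dist(u,v)$, with $\Ot(m)$ work.

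Next, each vertex $v\neq u$ reachable from $u$ picks an edge $xv$ with $\dist(u,x)+w(xv)=\dist(u,v)$. A cycle of picked edges would have weight zero, and we excluded such cycles in Section~\ref{sec:prelim}. Hence the picked edges form a shortest path tree from $u$. Lemma~\ref{lem:guide} turns it into a guide.

Level $j$ takes $\Ot(|H_j|\cdot m)=\Ot(mn)$ work and polylogarithmic depth, and there are $O(\log n)$ levels. As $H_0=V$, the last level gives the required output.
\end{proof}

\begin{corollary}
The transitive closure of a digraph can be computed deterministically with $\Ot(mn)$ work and polylogarithmic depth. So can a minimum-weight cycle of a real-weighted digraph with no negative cycle.
\end{corollary}
\begin{proof}
For the first claim, use unit weights and list the pairs at finite distance. For the second, pick an edge $xy$ minimizing $w(xy)+\dist(y,x)$, and close it with the path to $x$ in the tree of $y$.
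\end{proof}

Since the weights are only added and compared, our algorithm can also be used in Megiddo's parametric search~\cite{Megiddo83}. In the last corollary we allow multiplication and division at unit cost.

\begin{corollary}
Let $G$ be a digraph containing a cycle, with costs $c:E\to\mathbb{R}$ and times $t:E\to\mathbb{R}_{>0}$. A cycle $C$ minimizing $c(C)/t(C)$ can be found deterministically with $\Ot(mn)$ work and polylogarithmic depth.
\end{corollary}
\begin{proof}
Let $\lambda^*$ be the minimum ratio. The weights $c-\lambda t$ have a negative cycle if and only if $\lambda>\lambda^*$. So for any given $\lambda$, one run of Theorem~\ref{thm:hierarchy} decides whether $\lambda>\lambda^*$.

We simulate the same algorithm on the weights $c-(\lambda^*+\epsilon)t$, where $\epsilon>0$ is arbitrarily small, keeping each weight as a linear function of the unknown parameter. A comparison asks for the sign of such a function. If the function is not constant, its sign is determined by whether its root exceeds $\lambda^*$. In each of the polylogarithmically many parallel steps, we sort the $\Ot(mn)$ roots and locate $\lambda^*$ among them by binary search, using $O(\log n)$ runs of the decision procedure. The simulation returns a cycle that is negative for all sufficiently small $\epsilon>0$. The ratio of this cycle is therefore $\lambda^*$.
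\end{proof}

\end{document}
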